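\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\P{\mathbf P}
\def\Pp{\mathbf P^\perp}
\def\vt{\vartheta}
\def\B{\mathcal B}
\def\W{\mathcal W}
\def\Y{\mathcal Y}
\def\X{\mathcal X}
\def\Z{\mathcal Z}
\def\St{\mathbb S}
\def\HH{\mathbf H}
\def\rmd{\,\mathrm d}
\def\wt{\widetilde}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Large-time behavior of the Boltzmann equation beyond Navier--Stokes]
{Large-time behavior of the Boltzmann equation beyond Navier--Stokes: three-dimensional contact waves and the ghost effect}
\author{Claude}
\date{Autonomous unpublished manuscript}

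\begin{abstract}
Small localized perturbations of a Maxwellian in $\R^3$ are described for large time by the compressible Navier--Stokes equations. We show that this principle fails when the temperature at infinity depends on the direction, however slightly. For all cutoff potentials $-3<\gamma\le1$ we construct global solutions with such a far field, at fixed Knudsen number. We prove that they converge, with a rate, to a self-similar solution of the ghost-effect system, and we identify the profile of their microscopic part. The limit system contains a thermal stress of Burnett order. For Maxwell molecules, and for every $\gamma$ outside a discrete set, we deduce that no solution of the compressible Navier--Stokes equations has the same large-time behavior.
\end{abstract}

\keywords{Boltzmann equation, large-time behavior, contact wave, ghost effect, soft potentials}
\subjclass[2020]{35Q20, 35B40, 35C06, 76P05}
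\maketitle
\tableofcontents

\section{Introduction}
\subsection{Problem}
This paper concerns the Cauchy problem
\begin{equation}\label{B}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,\qquad x,v\in\R^3.
\end{equation}
We use the symmetrized collision operator
\[
Q(F,G)=\frac12\int_{\R^3\times S^2}|v-v_*|^\gamma b(\cos\varphi)\,(F'G'_*+F'_*G'-FG_*-F_*G)\rmd v_*\rmd\omega .
\]
Here $v'=v-[(v-v_*)\cdot\omega]\omega$, $v'_*=v+v_*-v'$ and $\cos\varphi=|(v-v_*)\cdot\omega|/|v-v_*|$. Our standing assumptions are
\[
-3<\gamma\le1,\qquad 0<b(z)\le Cz\quad(0<z\le1).
\]

Small localized perturbations of a Maxwellian are well understood. Global solutions are obtained by spectral methods \cite{UA} or by energy methods \cite{Guo04,LYY}, and they decay like $t^{-3/4}$ in $L^2$. For soft potentials, Strain \cite{Strain} bounded the microscopic part by $t^{-5/4+\varepsilon}$, and Lei--Wei--Yang--Zhao \cite{LWYZ} recently removed the $\varepsilon$. These are the rates of a viscous fluid and of its gradient. They reflect a general principle: \emph{for large time, the Boltzmann equation behaves like the compressible Navier--Stokes system.}

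Kawashima--Matsumura--Nishida \cite{KMN} proved this principle for localized data and hard potentials; see \cite{CWW} for a recent one-dimensional refinement. It also holds for planar waves joining different Maxwellians. In particular, a small temperature jump at constant pressure produces the same viscous contact wave for both models, by Huang--Yang \cite{HY} and Huang--Xin--Yang \cite{HXY}. Composite waves are treated in \cite{WY}, and planar contact waves of the Navier--Stokes system in $\R^3$ in \cite{HLWX,LL}.

A different picture is known in the limit of small Knudsen number. Slow flows with finite temperature variations feel a thermal stress which the Navier--Stokes equations omit. This \emph{ghost effect} was found formally by Kogan--Galkin--Fridlender \cite{KGF} and developed by Sone \cite{Sone}; see also \cite{DEL,BLUY}. Esposito--Guo--Marra--Wu \cite{EGMW} justified it for steady flows in bounded domains, and Huang--Wang--Wang--Yang \cite{HWWY} justified the corresponding one-dimensional diffusion limit. In planar geometry the thermal stress is absorbed into the pressure, so planar waves do not detect it.

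We ask whether the Navier--Stokes principle survives for contact waves that are not planar. Thus the Knudsen number is fixed, the pressure is constant at infinity, and the temperature tends to a function $\theta_\infty(x/|x|)$. We determine the large-time behavior in this setting and show that the answer is negative.

\subsection{Reformulation}
Let $M_{[\rho,u,\theta]}=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$, and put
\[
\mu=M_{[1,0,1]},\quad M_\vt=M_{[1/\vt,0,\vt]},\quad \psi_\vt=\partial_\vt M_\vt,\quad L_\vt G=-2Q(M_\vt,G),\quad L=L_1=\nu-K.
\]
The collision frequency satisfies $\nu\sim\langle v\rangle^\gamma$. Let $\P$ be the orthogonal projection of $L^2(\mu^{-1}\rmd v)$ onto $\mu\operatorname{Span}\{1,v,|v|^2\}$, and let $\Pp=I-\P$. We call $G$ \emph{microscopic} if $\P G=0$. Write $A^\circ$ for the traceless part of a matrix $A$, and set
\[
\Pi[G]=\int(v\otimes v)^\circ G\rmd v,\qquad q[G]=\frac15\int|v|^2vG\rmd v,\qquad \St(u)=(\nabla u+\nabla u^T)^\circ .
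\]

For $\vt$ near $1$, the operator $R_\vt=(L_\vt+\P)^{-1}$ exists and inverts $L_\vt$ on microscopic functions (Lemma \ref{inv}). The function $v\psi_\vt$ is microscopic, and we define
\[
\B_\vt=-R_\vt(v\psi_\vt).
\]
By $O(3)$ invariance, $\B_\vt$ is $v$ times a radial function. For the same reason, there are scalars $\kappa,\lambda,k_1,k_2$ such that, for all vectors $e$ and symmetric matrices $A$,
\begin{equation}\label{coef}
\begin{gathered}
q[\B_\vt\cdot e]=-\kappa(\vt)e,\qquad \Pi[R_\vt(\vt^{-1}M_\vt\,v\otimes v:A)]=2\lambda(\vt)A^\circ,\\
-\Pi[R_\vt(v\otimes\B_\vt:A)]=k_1(\vt)A^\circ,\\
\Pi\big[R_\vt\big(Q(\B_\vt\cdot e,\B_\vt\cdot e)-(v\cdot e)\,\partial_\vt\B_\vt\cdot e\big)\big]=k_2(\vt)(e\otimes e)^\circ .
\end{gathered}
\end{equation}
Here $\lambda>0$ is the Chapman--Enskog viscosity and $\frac52\kappa>0$ is the heat conductivity. By scaling, both are multiples of $\vt^{1-\gamma/2}$. The \emph{thermal stress coefficient} is
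\[
\beta=k_2-k_1' ,
\]
and the ghost-effect system is
\begin{equation}\label{ghost}
\begin{cases}
\partial_t(1/\vt)+\dv(u/\vt)=0,\qquad \dv(u-\kappa(\vt)\nabla\vt)=0,\\
\partial_t(u/\vt)+\nabla p+\dv\Sigma=0,\qquad
\Sigma=\vt^{-1}u\otimes u-\lambda(\vt)\St(u)+\beta(\vt)\nabla\vt\otimes\nabla\vt .
\end{cases}
\end{equation}
With $\beta$ replaced by $0$, it is the zero Mach number limit of the Navier--Stokes--Fourier system.

We next describe our unknowns. For $F$ near $\mu$, define the momentum $m$, the pressure deviation $\pi$ and a modulated temperature $\vt$ by
\[
m=\int vF\rmd v,\qquad 1+\pi=\frac13\int|v|^2F\rmd v,\qquad \rho=\int F\rmd v=\frac{1+3\pi/5}{\vt}.
\]
Then
\begin{equation}\label{dec}
F=M_\vt+S+H,\qquad S=M_\vt\Big(m\cdot v+\frac{\pi|v|^2}{5\vt}\Big)+\B_\vt\cdot\nabla\vt ,
\end{equation}
with $H$ microscopic. Put
\[
j=\vt m-\kappa(\vt)\nabla\vt,\qquad \Phi'(\vt)=\kappa(\vt)/\vt,\qquad\text{so that}\qquad m=j/\vt+\nabla\Phi(\vt).
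\]
We have $q[F]=j+q[H]$, $\Pi[F]=\Pi[H]$ and $L_\vt S=-v\cdot\nabla M_\vt$. Hence \eqref{B} and its conservation laws give
\begin{align}
(1+\tfrac35\pi)\partial_t\vt+\vt m\cdot\nabla\vt-\vt\dv(\kappa\nabla\vt)+\vt\dv q[H]&=0,\label{E1}\\
\tfrac35\partial_t\pi+\dv(j+q[H])&=0,\label{E2}\\
\partial_t(j/\vt)+\nabla(\pi+\partial_t\Phi(\vt))+\dv\Pi[H]&=0,\label{E3}\\
(\partial_t+v\cdot\nabla)(S+H)+\psi_\vt\partial_t\vt+L_\vt H-Q(S+H,S+H)&=0.\label{E4}
\end{align}
Equation \eqref{E1} is the mass equation, with $\partial_t\pi$ eliminated by \eqref{E2}.

\subsection{Main results}
Let $\theta_\infty$ be homogeneous of degree zero on $\R^3$, with
\[
\delta=\|\theta_\infty-1\|_{C^8(S^2)}
\]
small. Proposition \ref{profile} provides a self-similar solution $\Theta(x/\sqrt t)$, $t^{-1/2}U(x/\sqrt t)$ of \eqref{ghost} whose temperature at infinity is $\theta_\infty$. With $\tau=1+t$, we define the \emph{contact wave}
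\[
\bar\vt(t,x)=\Theta(x/\sqrt\tau),\qquad \bar u(t,x)=\tau^{-1/2}U(x/\sqrt\tau).
\]
Fix a smooth function $\chi_0$ which vanishes near $0$ and equals $1$ for $|x|\ge1$, and set
\[
\theta_0=1+\chi_0(\theta_\infty-1),\qquad u_0=\kappa(\theta_0)\nabla\theta_0,\qquad
\|g\|_{\Z^k}=\sup_v\mu(v)^{-3/4}\|g(\cdot,v)\|_{H^k_x}.
\]

\begin{theorem}\label{T1}
Let $-3<\gamma\le1$ and $F_0=M_{[1/\theta_0,u_0,\theta_0]}+g_0\ge0$. If $\epsilon_0=\delta+\|g_0\|_{\Z^3}$ is sufficiently small, then \eqref{B} has a unique global mild solution $F\ge0$ with $|F-\mu|\lesssim\epsilon_0\mu^{3/4}$. It satisfies
\begin{equation}\label{unif}
\lim_{t\to\infty}\sup_x\|F(t,x,\cdot)-M_{\bar\vt(t,x)}\|_{L^2(\mu^{-1}\rmd v)}=0 .
\end{equation}
Its density $\rho$, velocity $u$ and temperature $\theta$ satisfy
\begin{equation}\label{main}
\begin{gathered}
\sup_{t\ge0}\big(\|u-\bar u\|_{L^2}+\|\nabla(\theta-\bar\vt)\|_{L^2}+\|\theta-\bar\vt\|_{L^6}+\|\rho\theta-1\|_{L^2}\big)\lesssim\epsilon_0,\\
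\int_0^\infty\|u-\bar u\|_{L^\infty}^2\rmd t\lesssim\epsilon_0^2 .
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{rate}
\|\sqrt\tau\,u(t,\sqrt\tau\,\cdot)-U\|_{L^2}+\|\theta(t,\sqrt\tau\,\cdot)-\Theta\|_{\dot H^1\cap L^6}\lesssim\epsilon_0\tau^{-1/4}.
\end{equation}
For every $R>0$, the microscopic part satisfies
\begin{equation}\label{micro}
\big\|\sqrt\tau\,(F-M_{[\rho,u,\theta]})(t,\sqrt\tau\,\cdot)-\B_\Theta\cdot\nabla\Theta\big\|_{L^2(B_R;L^2(\mu^{-1}\rmd v))}\le C_R\,\epsilon_0\tau^{-1/4}.
\end{equation}
\end{theorem}

To compare with fluid dynamics, call $(\rho^*,u^*,\theta^*)$ a \emph{Navier--Stokes flow} if it is $C^2$ on some $(T_0,\infty)\times\R^3$, the functions $\rho^*,\theta^*,1/\theta^*$ are nonnegative and bounded, and
\begin{equation}\label{NS}
\partial_t(\rho^*u^*)+\dv(\rho^*u^*\otimes u^*)+\nabla p^*=\dv(\lambda(\theta^*)\St(u^*))
\end{equation}
for some $p^*$. No initial data, equation of state or energy equation is prescribed. The scale-invariant distance between such a flow and the fields of $F$ is
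\[
\mathcal D_R(T)=T^{-3/2}\int_T^{2T}\!\!\int_{|x|\le R\sqrt T}\Big(|u-u^*|^2+|\nabla(\theta-\theta^*)|^2+\frac{|\rho-\rho^*|^2+|\theta-\theta^*|^2}{T}\Big)\rmd x\rmd t .
\]
By \eqref{main}, the same distance between the fields of $F$ and $(1/\bar\vt,\bar u,\bar\vt)$ is $O(T^{-1/2})$.

\begin{theorem}\label{T2}
\textup{(i)} Fix $b$. Then $\beta(1)$ is a real analytic function of $\gamma\in(-3,1]$, and it is negative at $\gamma=0$. Hence it has only finitely many zeros in each compact subset of $(-3,1]$.

\textup{(ii)} Suppose that $\beta(1)\ne0$, that $\theta_\infty$ is not constant, and that $\epsilon_0$ is sufficiently small. Then there is $R>0$ such that, for the solution in Theorem \ref{T1} and every Navier--Stokes flow,
\[
\liminf_{T\to\infty}\mathcal D_R(T)>0 .
\]
\end{theorem}

\begin{remark}
If $\theta_\infty$ is not constant, then $F_0$ has infinite relative entropy with respect to every global Maxwellian. By \eqref{rate} and \eqref{micro}, the velocity and the microscopic part then have exact size $t^{-1/2}$, in mean square over a region $|x|\le R\sqrt t$.
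\end{remark}

\begin{remark}\label{seven}
The discrepancy is as large as the rotational motion itself. The divergence-free part of $U$ is $O(\delta^2)$. For Maxwell molecules, dropping $\beta$ from \eqref{ghost} multiplies its leading term by $7/3$; see the Appendix.
\end{remark}

\begin{remark}
There are three limitations. The wave is weak. The far-field velocity $u_0=O(1/|x|)$ is tied to the temperature, as it is for the planar wave. Finally, we do not prove that the exceptional set of $\gamma$ is empty. For hard spheres the thermal stress coefficient is known numerically to be nonzero \cite{Sone}, but we do not rely on this.
\end{remark}

\subsection{Strategy of the proof}
\subsubsection{The obstruction to the usual energy method}
A perturbation $\tilde u$ of the velocity advects the background temperature. An $L^2$ estimate therefore contains the term $\int\tilde\vt\,\tilde u\cdot\nabla\bar\vt$. Since $|\nabla\bar\vt|\sim\delta t^{-1/2}$, Gronwall's inequality allows growth like $e^{C\delta\sqrt t}$. Nor can the wave be treated as a perturbation of the semigroup at $\mu$, because the sound speed has no constant limit at infinity.

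\subsubsection{An energy with two levels}
We use three ingredients.

\emph{(i) Modulation.} In \eqref{dec} the temperature is carried nonlinearly by $M_\vt$. We measure its perturbation in $\dot H^1$ and all the others in $L^2$. The decomposition is a variant of that of Liu--Yang--Yu \cite{LYY}, and $j$ plays the role of Alazard's effective velocity \cite{Alazard}.

\emph{(ii) Two Hardy inequalities.} Most background terms are absorbed by Hardy's inequality in $x$, as in the work of Karch--Pilarczyk \cite{KP} on Landau jets. Terms like $\tilde\vt\,\nabla^2\bar\vt$ would need a second-order Hardy inequality, which fails in $\R^3$. For these we use Hardy's inequality in $t$.

\emph{(iii) A triangular structure.} We estimate first the highest derivatives, then the temperature, and then $(j,\pi,H)$. Each step depends on the later ones only through small terms. No decay rate is used to close the estimates, so no spectral gap is needed.

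The resulting error is bounded in $L^2$, whereas $\bar u$ has $L^2$ norm of order $t^{1/4}$ on $|x|\le R\sqrt t$. This gives the rate $t^{-1/4}$.

\subsection{Notation}
\begin{itemize}
\item $A\lesssim B$ means $A\le CB$, with $C$ independent of $t$, $\delta$ and $g_0$.
\item $|G|_2$, $|G|_\nu$ and $|G|_{1/\nu}$ are the $L^2_v$ norms with weights $1/\mu$, $\nu/\mu$ and $1/(\nu\mu)$.
\item $X_a$ is the space with norm $\sup_v\mu^{-a}|G|$. We use only $a\in\{\frac34,\frac45,\frac9{10}\}$.
\item $\|\cdot\|$ is the $L^2_x$ norm. In it, and in $H^k_x$ norms, functions of $v$ are measured by $|\cdot|_2$.
\item $\|\cdot\|_T$ and $\|\cdot\|_{T,*}$ are $L^2((0,T)\times\R^3)$ norms, in which functions of $v$ are measured by $|\cdot|_\nu$ and $|\cdot|_{1/\nu}$, respectively.
\item $\mathbb P$ is the Leray projection.
\end{itemize}

\subsection{Outline of the paper}
Section \ref{S2} contains the estimates on the collision operator. Section \ref{S3} constructs the wave and an approximate solution. Section \ref{S4} proves global existence, and Section \ref{S5} proves Theorems \ref{T1} and \ref{T2}(ii). Theorem \ref{T2}(i) is proved in the Appendix.

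\section{Preliminaries}\label{S2}
The estimates in this section are of a standard type. We prove them in the form that we need.

\subsection{Nonlinear analysis}
Let $Q^\sharp$ be $Q$ with all four terms taken with a plus sign.

\begin{lemma}\label{bil}
For $F,G\ge0$,
\[
Q^\sharp(F,G)\lesssim\nu\mu^a|F|_{X_a}|G|_{X_a},\qquad |Q^\sharp(F,G)|_{1/\nu}\lesssim|F|_{X_{3/4}}|G|_\nu .
\]
\end{lemma}
\begin{proof}
The first bound follows from $\mu'\mu'_*=\mu\mu_*$. For the second, write $F=\sqrt\mu f$ and $G=\sqrt\mu g$. Apply Cauchy--Schwarz in $(v_*,\omega)$, and then exchange primed and unprimed variables. This gives
\[
|Q^\sharp(F,G)|_{1/\nu}^2\lesssim\iint|v-v_*|^\gamma f^2g_*^2\rmd v\rmd v_* .
\]
Since $f^2\le|F|_{X_{3/4}}^2\mu^{1/2}$, the claim follows.
\end{proof}

We often combine this lemma with Minkowski's inequality: for $1/p+1/r=1/2$,
\begin{equation}\label{mink}
\|Q(F,G)(\cdot,v)\|_{L^2_x}\le Q^\sharp(\|F\|_{L^p_x},\|G\|_{L^r_x})(v).
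\end{equation}

\subsection{Linear analysis}
We use two classical facts \cite{Guo03,DHWY}. First, $L$ is symmetric in $L^2(\mu^{-1}\rmd v)$, and
\begin{equation}\label{coer}
\langle LG,G\rangle\gtrsim|\Pp G|_\nu^2 .
\end{equation}
Second, $K$ has a kernel $k(v,w)$ which is $O(|v-w|^{-p})$ on bounded sets, for some $p<3$. Below, $|K|$ is the operator with kernel $|k|$.

\begin{lemma}\label{K}
For each $\eta>0$ we can write $K=K_s+K_b$, where $K_b$ has a bounded, compactly supported kernel and
\[
|K_s|\mu^a\le\eta\nu\mu^a,\qquad |K_sG|_{1/\nu}\le\eta|G|_\nu .
\]
\end{lemma}
\begin{proof}
We have
\[
\mu^{-a}|K|\mu^a\le\int|v-v_*|^\gamma b\,\mu_*^a\big((\mu')^{1-a}+(\mu'_*)^{1-a}+\mu^{1-a}\big)\rmd v_*\rmd\omega .
\]
This is $o(\nu)$ as $|v|\to\infty$. Indeed, the region $|v_*|>|v|/2$ contributes an exponentially small amount. On its complement dominated convergence applies, because $|v'|,|v'_*|\to\infty$ for fixed $v_*$ and $\varphi\in(0,\pi/2)$.

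Let $K_b$ be the part of $K$ on $\{|v|,|w|\le R,\ |v-w|\ge1/R\}$. For $v$ in a bounded set, $|K_s|\mu^a\to0$ uniformly as $R\to\infty$. This follows from the local bound on $k$ and from $|K|\mu^{a/2}\lesssim1$. The first inequality is proved. The second follows from it by Schur's test, since the truncation is symmetric.
\end{proof}

\begin{lemma}\label{inv}
For $(\vt,u)$ near $(1,0)$, the operator $G\mapsto-2Q(M_\vt(\cdot-u),G)+\P G$ is an isomorphism $X_a\to\nu X_a$. Its inverse is analytic in $(\vt,u)$ and preserves microscopic functions.
\end{lemma}
\begin{proof}
Let $h\in\nu X_a$. By \eqref{coer} and the Lax--Milgram theorem, $(L+\P)G=h$ has a unique solution with $|G|_\nu\lesssim|h|_{1/\nu}$. It satisfies
\[
G=(I-\nu^{-1}K_s)^{-1}\nu^{-1}(h+K_bG-\P G).
\]
By Lemma \ref{K}, the Neumann series converges both in $|\cdot|_\nu$ and in $X_a$. Thus $|G|_{X_a}\lesssim|h/\nu|_{X_a}$. Lemma \ref{bil} treats nearby $(\vt,u)$ by perturbation. The last assertion follows from $\P Q=0$.
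\end{proof}

\begin{lemma}\label{layer}
For $\vt$ near $1$, the function $E_\vt(t)=e^{-tL_\vt}\B_\vt$ is odd and microscopic, and $|\partial_\vt^kE_\vt(t)|_{X_{4/5}}\le C_k\tau^{-3}$.
\end{lemma}
\begin{proof}
The evolution preserves parity and moments. By Cauchy's estimates, it suffices to treat $k=0$ for complex $\vt$ near $1$. Lemma \ref{bil} and \eqref{coer} give
\[
\tfrac{\mathrm d}{\mathrm dt}|E|_2^2+c|E|_\nu^2\le0 .
\]
Duhamel's formula for $\partial_t+\nu$, with Lemmas \ref{bil} and \ref{K}, then gives $|E|_{X_{9/10}}\lesssim1$. Hence $|E|_2^2\lesssim R^3|E|_\nu^2+e^{-cR^2}$ for $R\ge1$. Taking $R=\tau^{1/5}$ on $[0,t]$, we obtain $|E(t)|_2\lesssim e^{-c\tau^{2/5}}$.

Let $y(t)=\sup_{s\ge t}|E(s)|_{X_{4/5}}$. For $|v|\ge\tau^{1/5}$ use the bound in $X_{9/10}$. For $|v|\le\tau^{1/5}$ use Duhamel's formula on $[t/2,t]$. If $\eta$ and $|\vt-1|$ are small, this gives $y(t)\le\frac1{16}y(t/2)+Ce^{-c\tau^{2/5}}$. Iteration yields $y\lesssim\tau^{-3}$.
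\end{proof}

\begin{lemma}\label{lin}
If $\partial_t\phi+v\cdot\nabla\phi+L\phi=s_1+s_2$ and $\P s_1=0$, then
\begin{multline*}
\sup_{[0,T]}\|\phi\|_{H^1}+\|\Pp\phi\|_T+\|\nabla\phi\|_T\\
\lesssim\|\phi(0)\|_{H^1}+\|s_1\|_{T,*}+\|\nabla s_1\|_{T,*}+\|s_2\|_{T,*}+\int_0^T\|s_2\|_{H^1}\rmd t .
\end{multline*}
\end{lemma}
\begin{proof}
The energy identities for $\phi$ and $\nabla\phi$, with \eqref{coer}, bound everything except $\|\nabla\P\phi\|_T$. For this term we use the macroscopic estimate of \cite{Guo04,Duan}, in its time-integrated form
\[
\|\nabla\P\phi\|_T\lesssim\sup_{[0,T]}\|\phi\|_{H^1}+\|\Pp\phi\|_T+\|\nabla\Pp\phi\|_T+\|s_1+s_2\|_{T,*}.
\]
It involves only finitely many velocity moments of the equation, and so holds for all $\gamma$.
\end{proof}

\section{The contact wave}\label{S3}
\subsection{The self-similar profile}
Let $D=y\cdot\nabla_y$ and
\[
\HH^k=\{f:\ D^lf\in H^{k-2l}(\R^3),\ l=0,1,2\},\qquad k=6,7,8 .
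\]
These spaces are algebras, and $\mathbb P$ is bounded on them because it commutes with $D$. Set $\Theta_0=e^{\kappa(1)\Delta}\theta_\infty$. Then
\begin{equation}\label{T0}
|\nabla^k(\Theta_0-1)|\lesssim\delta\langle y\rangle^{-k}\ \ (k\le8),\qquad D\Theta_0=-2\kappa(1)\Delta\Theta_0,\qquad \|\Theta_0-\theta_0\|_{H^4}\lesssim\delta .
\end{equation}
The last bound holds because $\Delta\theta_0\in H^4$ and $\theta_\infty-\theta_0$ has compact support. Since $\langle y\rangle^{-2}\in L^2$, both $\nabla^2\Theta_0$ and $\nabla\Theta_0\otimes\nabla\Theta_0$ belong to $\HH^6$.

\begin{proposition}\label{profile}
For small $\delta$, system \eqref{ghost} has a solution $\big(\Theta,\,t^{-1/2}U,\,t^{-1}\mathcal P\big)(x/\sqrt t)$ with
\begin{gather*}
\Theta=\Theta_0+\Theta_1,\qquad U=\kappa(\Theta)\nabla\Theta+J,\qquad \dv J=0,\\
\|\Theta_1\|_{\HH^8}+\|J\|_{\HH^7}\lesssim\delta^2,\qquad \|\mathcal P\|_{H^6}+\|D\mathcal P\|_{H^4}\lesssim\delta .
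\end{gather*}
\end{proposition}
\begin{proof}
\emph{Step 1. The linear equation.} For $c>0$, the equation $-\frac12DV-c\Delta V=N$ is solved by $V=T_cN$, where
\[
\widehat{T_cN}(\xi)=\int_0^1e^{-c(1-s)|\xi|^2}s^{1/2}\widehat N(\sqrt s\,\xi)\rmd s .
\]
The part $s\le\frac12$ maps $L^2$ into every $H^k$, by Minkowski's inequality. For the part $s\ge\frac12$, use $\int_0^1\langle\xi\rangle^2e^{-c(1-s)|\xi|^2}\rmd s\lesssim1$, Cauchy--Schwarz and the substitution $\zeta=\sqrt s\,\xi$. This shows that $T_c:H^k\to H^{k+2}$ is bounded. Since $DV=-2(N+c\Delta V)$, so is $T_c:\HH^6\to\HH^8$.

\emph{Step 2. The fixed point.} Take $\Theta_1$ and a matrix field $Y$ in the ball of radius $\delta$ of $\HH^8$. Put $Z=-\mathbb P\dv Y$. Then $Z$ belongs to
\[
\mathbf K=\{Z\in\HH^7:\ D^lZ\in\dot H^{-1},\ l=0,1,2\}.
\]
For $l\le2$, the function $D^l(1-1/\Theta)$ is $O(\delta)$ in $L^\infty$, and its gradient is $O(\delta)$ in $\langle y\rangle^{-1}L^\infty+L^3$. By the Hardy and Sobolev inequalities, it is a multiplier of norm $O(\delta)$ on $\dot H^1$, and hence on $\dot H^{-1}$. So multiplication by $1-1/\Theta$ has norm $O(\delta)$ on $\mathbf K$. Therefore
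\[
J=Z+\mathbb P\big((1-1/\Theta)J\big)
\]
has a unique solution $J\in\mathbf K$. It satisfies $\dv J=0$ and $\mathbb P(J/\Theta)=Z$.

Let $U=\kappa(\Theta)\nabla\Theta+J$, let $\Sigma$ be the tensor in \eqref{ghost} formed from $(\Theta,U)$, and define
\begin{align*}
N_1&=(\Theta\kappa(\Theta)-\kappa(1))\Delta\Theta+(\Theta\kappa'(\Theta)-\kappa(\Theta))|\nabla\Theta|^2-J\cdot\nabla\Theta,\\
N_2&=\Sigma+\lambda(1)\St(Z+\kappa(1)\nabla\Theta).
\end{align*}
These expressions are at least quadratic in $(\Theta-1,Z)$. By \eqref{T0}, they are $O(\delta^2)$ in $\HH^6$, with Lipschitz constant $O(\delta)$ in $(\Theta_1,Y)$. Hence the map $(\Theta_1,Y)\mapsto(T_{\kappa(1)}N_1,T_{\lambda(1)}N_2)$ has a fixed point of size $O(\delta^2)$.

\emph{Step 3. The pressure.} The equation for $\Theta_1$ is the first equation of \eqref{ghost}. Since $\mathbb P\dv\St(Z+\kappa(1)\nabla\Theta)=\Delta Z$, the equation for $Y$ gives $\partial_t\mathbb P(u/\vt)+\mathbb P\dv\Sigma=0$. As $J/\Theta\in\mathbf K$, we can write $(I-\mathbb P)(J/\Theta)=\nabla\chi$ with $\chi\in\HH^8$. The momentum equation then holds with
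\[
\mathcal P=\tfrac12D(\chi+\Phi(\Theta))-\Delta^{-1}\dv\dv\Sigma ,
\]
and \eqref{T0} gives the bounds on $\mathcal P$.
\end{proof}

\subsection{An approximate solution}
We group the fields of \eqref{dec} and their derivatives as
\[
\W=(m,\pi,\nabla\vt,\nabla m,\nabla\pi),\qquad
\Y=(\nabla\W,\nabla^2\W,\partial_t\vt,\partial_t\nabla\vt,\partial_tm,\partial_t\pi,H,\nabla H,\nabla^2H).
\]
Bars denote the same quantities for the function $\bar F$ below. In part (i), functions of $v$ are measured in $X_{3/4}$.

\begin{proposition}\label{app}
There is a function $\bar F$ of the form \eqref{dec}, with modulated temperature $\bar\vt$ and momentum $\bar m=\bar u/\bar\vt$, which has the following properties.

\textup{(i)} We have $|\bar F-\mu|+|\bar\vt-1|\lesssim\delta$ and
\begin{equation}\label{b2}
|\bar\W|^2+|\bar\Y|+|\nabla^2\bar F|+|\nabla^3\bar F|\lesssim\delta/\tau .
\end{equation}
Every component $A$ of $\bar\W$, $\bar\Y$, $\tau\partial_t\bar j$ and $\nabla^k\bar F$, $1\le k\le3$, satisfies
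\begin{equation}\label{b1}
|A|\lesssim\delta,\qquad \big\||A|\phi\big\|\lesssim\delta\|\nabla\phi\|\quad\text{for }\phi\in\dot H^1\cap L^6 .
\end{equation}

\textup{(ii)} The barred fields satisfy \eqref{E1}--\eqref{E4} with right-hand sides $r_1,r_2,0,\mathcal R$, where
\[
\|\mathcal R/\nu\|_{\Z^3}\lesssim\delta\tau^{-3/4},\qquad \|\nabla^2\mathcal R/\nu\|_{\Z^1}+\|r_1\|_{H^1}+\|r_2\|\lesssim\delta\tau^{-5/4}.
\]

\textup{(iii)} $\|\bar F(0)-M_{[1/\theta_0,u_0,\theta_0]}\|_{\Z^3}\lesssim\delta$.
\end{proposition}
\begin{proof}
We omit bars in this proof. Step 1 is the classical expansion behind \eqref{ghost}; compare \cite{Sone,BLUY,EGMW}.

\emph{Step 1. The second-order term.} Put
\[
S_1=M_\vt\,m\cdot v+\B_\vt\cdot\nabla\vt,\qquad G=-\psi_\vt\partial_t\vt-v\cdot\nabla S_1+Q(S_1,S_1).
\]
The function $G$ is even in $v$. By \eqref{ghost},
\[
\int G\rmd v=-\partial_t(1/\vt)-\dv m=0,\qquad \int|v|^2G\rmd v=-5\dv j=0 .
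\]
Thus $H_2=R_\vt G\in X_{4/5}$ is even and microscopic, with $L_\vt H_2=G$ and $q[H_2]=0$.

We compute $\Pi[H_2]$. Differentiating $Q(M_\vt e^{s\,m\cdot v},M_\vt e^{s\,m\cdot v})=0$ twice at $s=0$ gives
\[
Q(M_\vt m\cdot v,M_\vt m\cdot v)=L_\vt\big(\tfrac12M_\vt(m\cdot v)^2\big).
\]
Next, $\B_\vt(\cdot-su)$ is the microscopic solution of the translate of $2Q(M_\vt,\B_\vt)=v\psi_\vt$. By Lemma \ref{inv}, it is differentiable in $s$ with values in $X_{4/5}$. Let $\dot\B$ be its derivative at $s=0$. Translating a microscopic function does not change $\Pi$, so $\Pi[\dot\B]=0$. Differentiating the translated equation gives
\[
2Q(M_\vt m\cdot v,\B_\vt)=L_\vt\dot\B-u\cdot\nabla_v(v\psi_\vt).
\]
Finally, $M_\vt m\cdot v=-u\cdot\nabla_vM_\vt$, so
\[
-v\cdot\nabla(M_\vt m\cdot v)=-\vt^{-1}M_\vt\,v\otimes v:\nabla u+(v\cdot\nabla\vt)\,u\cdot\nabla_v\psi_\vt .
\]
These three identities yield
\begin{align*}
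G={}&-\psi_\vt(\partial_t\vt+u\cdot\nabla\vt)-\vt^{-1}M_\vt\,v\otimes v:\nabla u+L_\vt\big(\tfrac12M_\vt(m\cdot v)^2+\dot\B\cdot\nabla\vt\big)\\
&-v\cdot\nabla(\B_\vt\cdot\nabla\vt)+Q(\B_\vt\cdot\nabla\vt,\B_\vt\cdot\nabla\vt).
\end{align*}
The map $\Pi R_\vt$ vanishes on radial functions. Also $\Pi R_\vt L_\vt=\Pi$, because $\Pi$ vanishes on $\ker L_\vt$. Hence \eqref{coef} gives
\[
\Pi[H_2]=\big(\vt^{-1}u\otimes u-\lambda\St(u)+k_1\nabla^2\vt+k_2\nabla\vt\otimes\nabla\vt\big)^\circ=\big(\Sigma+\nabla^2k_0(\vt)\big)^\circ,\qquad k_0'=k_1 .
\]
We choose $\pi=p+\frac13\operatorname{tr}\Sigma-\frac23\Delta k_0(\vt)$. Then \eqref{ghost} gives $\partial_tm+\nabla\pi+\dv\Pi[H_2]=0$.

\emph{Step 2. The errors.} We add an initial layer and set
\[
H=H_2+\Lambda,\qquad \Lambda(t,x)=-E_{\Theta(x)}(t)\cdot\nabla\Theta(x).
\]
This defines $\bar F$ through \eqref{dec}. Since $\Lambda$ is odd, $\Pi[\Lambda]=0$, and \eqref{E3} holds exactly. With $V=H_2+M_\vt\pi|v|^2/(5\vt)$, the other errors are
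\begin{gather*}
r_1=\tfrac35\pi\partial_t\vt+\vt\dv q[\Lambda],\qquad r_2=\tfrac35\partial_t\pi+\dv q[\Lambda],\\
\begin{aligned}
\mathcal R={}&\partial_t(S_1+V)+v\cdot\nabla V-Q(2S_1+V,V)\\
&+\big\{v\cdot\nabla\Lambda+(L_\vt-L_{\Theta(x)})\Lambda-Q(2S_1+2V+\Lambda,\Lambda)\big\}.
\end{aligned}
\end{gather*}

\emph{Step 3. The bounds.} The fields $m$, $\nabla\vt$ and $\tau\partial_tj$ have the form $\tau^{-1/2}f(x/\sqrt\tau)$, with $f=O(\delta)$ in $\langle y\rangle^{-1}L^\infty+H^3$. They satisfy \eqref{b1} by the Hardy and Sobolev inequalities.

For $n\ge2$, say that a term has \emph{order $n$} if it equals $\tau^{-n/2}c(\vt)f(x/\sqrt\tau)$, where $\|f\|_{H^3}\lesssim\delta$ and $c$ is smooth with values in the relevant velocity space. Such a term is $O(\delta\tau^{-n/2})$ in $L^\infty$ and $O(\delta)$ in $L^3$. Its $k$-th derivatives, $k\le3$, are $O(\delta\tau^{3/4-(n+k)/2})$ in $L^2$. Apart from the terms containing $\Lambda$, Proposition \ref{profile} and \eqref{T0} show that
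\begin{itemize}
\item $\pi$, $\Y$, $\nabla^2\bar F$, $\nabla^3\bar F$ and $\nabla(\bar F-M_\vt)$ are finite sums of terms of order at least $2$;
\item $\mathcal R$ is a finite sum of terms of order at least $3$, with coefficients in $\nu X_{3/4}$;
\item $r_1$ and $r_2$ have order $4$.
\end{itemize}

By Lemma \ref{layer}, $\tau^3\nabla^k\Lambda$ satisfies \eqref{b1} for $k\le3$, and $\nabla\Lambda=O(\delta\tau^{-3})$ in $H^3$. Moreover,
\[
\|\vt(t)-\Theta\|_{H^3}\le\int_0^t\|\partial_t\vt\|_{H^3}\lesssim\delta\tau^{3/4}.
\]
Applying \eqref{b1} to the products with $\Lambda$, we see that $\dv q[\Lambda]$ and the terms in braces are $O(\delta\tau^{-2})$ in $H^3$. This proves (i) and (ii).

At $t=0$ the layer cancels $\B_\vt\cdot\nabla\vt$, so $\bar F(0)=M_\Theta(1+U\cdot v/\Theta)+V(0)$. On the other hand,
\[
M_{[1/\theta_0,u_0,\theta_0]}=M_{\theta_0}(1+u_0\cdot v/\theta_0)+O(|u_0|^2),
\]
and the remainder is $O(\delta^2)$ in $\Z^3$. Now (iii) follows from \eqref{T0} and Proposition \ref{profile}.
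\end{proof}

\section{Global well-posedness}\label{S4}
\subsection{The a priori estimate}
The difference $g=F-\bar F$ solves
\begin{equation}\label{g}
\partial_tg+v\cdot\nabla g+Lg=\mathcal N-\mathcal R,\qquad \mathcal N=Q(2(\bar F-\mu)+g,g),\qquad \|g(0)\|_{\Z^3}\lesssim\epsilon_0 .
\end{equation}
For any expression $A$ in the fields, we write $\tilde A$ or $(A)^\sim$ for $A-\bar A$. Let $g\in L^\infty(0,T;\Z^3)$ solve \eqref{g}, and define
\[
\X=\sup_{[0,T]}\big(\|\wt\W\|_{H^2}+\|\tilde H\|+\|\nabla g\|_{\Z^2}\big)+\|\tilde\vt/\tau\|_T+\|\wt\Y\|_T+\|\nabla^2g\|_T+\|\nabla^3g\|_T .
\]
Note that $\X$ contains neither $\sup\|\tilde\vt\|$ nor $\sup\|g\|$. Put $\varepsilon=\delta+\X$. By Sobolev's inequality,
\[
|\vt-1|+|\W|+|F-\mu|_{X_{3/4}}+|H|_{X_{3/4}}\lesssim\varepsilon .
\]

\begin{proposition}\label{apriori}
If $\varepsilon$ is sufficiently small, then $\X\lesssim\epsilon_0$, uniformly in $T$.
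\end{proposition}

The next lemma allows us to freeze almost all coefficients.

\begin{lemma}\label{freeze}
Let $c=c(\vt,\W)$ be smooth, with values in a Banach space. Let $Y$ be a component of $\Y$, and let $W_1,W_2$ be components of $\W$. Then, in $L^2((0,T)\times\R^3)$,
\[
(cY)^\sim=c(1,0)\tilde Y+O(\varepsilon\X),\qquad (cW_1W_2)^\sim=O(\varepsilon\X).
\]
If $Y$ depends on $v$, the values of $c$ are bounded linear maps on the space with norm $|\cdot|_\nu$.
\end{lemma}
\begin{proof}
We have $|\tilde c|\lesssim|\tilde\vt|+|\wt\W|$ and
\begin{align*}
(cY)^\sim-c(1,0)\tilde Y&=(c-c(1,0))\tilde Y+\tilde c\,\bar Y,\\
(cW_1W_2)^\sim&=c\,(\tilde W_1\tilde W_2+\bar W_1\tilde W_2+\tilde W_1\bar W_2)+\tilde c\,\bar W_1\bar W_2 .
\end{align*}
The first term is $O(\varepsilon\X)$. By \eqref{b2}, the terms containing $\tilde\vt$ are bounded by $C\delta\|\tilde\vt/\tau\|_T$. By \eqref{b1}, products of $\wt\W$ with a barred factor are bounded by $C\delta\|\nabla\wt\W\|_T$. Finally, $\||\wt\W|^2\|_T\lesssim\sup\|\wt\W\|_{L^3}\|\nabla\wt\W\|_T\lesssim\X^2$.
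\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Call a number $A\ge0$ \emph{controlled} if, for every $\eta>0$,
\[
A\le\eta\X+C_\eta(\epsilon_0+\varepsilon\X).
\]
If $A$ is controlled, then so is $(A\X)^{1/2}$. It suffices to show that $\X$ is controlled. All suprema below are over $[0,T]$.

\emph{Step 1. The highest derivatives.} We claim that $\|\nabla^k\mathcal N\|_{T,*}\lesssim\varepsilon\X$ for $k=2,3$. We use Lemma \ref{bil} on each term $Q(\nabla^{k-i}(\bar F-\mu),\nabla^ig)$.
\begin{itemize}
\item If $i\ge2$, the first factor is $O(\delta)$.
\item If $i=1$, apply \eqref{b1} with $\phi=|\nabla g|_\nu$.
\item If $i=0$, use $|g|_\nu\lesssim|\tilde\vt|+|\wt\W|+|\tilde H|_\nu$, together with \eqref{b2} and \eqref{b1}.
\end{itemize}
In the terms coming from $Q(g,g)$, one factor has at most one derivative and is bounded by $C\X\mu^{3/4}$. This settles all of them except $Q(\nabla g,\nabla g)$. For that term, use \eqref{mink} with $(p,r)=(3,6)$.

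Lemma \ref{lin} for $\phi=\nabla^2g$ and Proposition \ref{app}(ii) now show that
\begin{equation}\label{c1}
\sup\|\nabla^2g\|_{H^1}+\|\Pp\nabla^2g\|_T+\|\nabla^3g\|_T\quad\text{is controlled.}
\end{equation}
The moments of $g$ are $\tilde\rho,\tilde m,\tilde\pi$. Lemma \ref{freeze} gives, in the norm $\|\cdot\|_T$,
\begin{gather}
\nabla^3\tilde\rho=\nabla^3(\tfrac35\tilde\pi-\tilde\vt)+O(\varepsilon\X),\notag\\
\nabla^2g=\nabla^2\big\{\psi_1\tilde\vt+\mu(v\cdot\tilde m+\tfrac15|v|^2\tilde\pi)\big\}+\B_1\cdot\nabla\nabla^2\tilde\vt+\nabla^2\tilde H+O(\varepsilon\X).\label{d2}
\end{gather}
By the first identity, $\|\nabla^3(\tilde\vt,\tilde m,\tilde\pi)\|_T$ is controlled. The projection $\Pp$ annihilates the braces in \eqref{d2}, so $\|\nabla^2\tilde H\|_T$ is controlled. By the interpolation inequality $\|\nabla f\|_T^2\lesssim\|f\|_T\|\nabla^2f\|_T$, so are $\|\nabla\tilde H\|_T$ and $\|\nabla^2(\tilde m,\tilde\pi)\|_T$.

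\emph{Step 2. The temperature.} Apply Lemma \ref{freeze} to \eqref{E1} and to its gradient. For $k=0,1$ we obtain
\[
\big\|\nabla^k\big(\partial_t\tilde\vt-\kappa(1)\Delta\tilde\vt+\dv q[\tilde H]\big)\big\|_T\lesssim\epsilon_0+\varepsilon\X .
\]
For $k=0$ we use the energy estimate for the heat equation. For $k=1$ we simply solve for $\partial_t\nabla\tilde\vt$. Together with Step 1, this shows that
\begin{equation}\label{c2}
\sup\|\nabla\tilde\vt\|+\|\nabla^2\tilde\vt\|_T+\|\partial_t\tilde\vt\|_T+\|\partial_t\nabla\tilde\vt\|_T\quad\text{is controlled.}
\end{equation}
Hardy's inequality in time gives $\|\tilde\vt/\tau\|_T\lesssim\|\tilde\vt(0)\|+\|\partial_t\tilde\vt\|_T$, so this norm is controlled as well.

\emph{Step 3. Velocity, pressure and microscopic part.} The definition of $j$, \eqref{b1} and Lemma \ref{freeze} give
\begin{equation}\label{jm}
\sup\|\tilde j\|_{H^1}+\|\nabla_{t,x}\tilde j\|_T\lesssim\X,\qquad
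\|\nabla\tilde m-\nabla\tilde j-\kappa(1)\nabla^2\tilde\vt\|_T\lesssim\varepsilon\X .
\end{equation}
Subtract the two versions of \eqref{E4}. By Lemma \ref{bil}, the term $(Q(H,H))^\sim=Q(H+\bar H,\tilde H)$ is $O(\varepsilon\X)$ in $\|\cdot\|_{T,*}$. Lemma \ref{freeze} covers all the other nonlinear terms. The frozen coefficients of $\partial_t\tilde\vt$, $\partial_t\tilde m$ and $\partial_t\tilde\pi$ lie in $\ker L$. Applying $\Pp$ and using \eqref{jm}, we therefore find
\begin{equation}\label{H}
\partial_t\tilde H+\Pp(v\cdot\nabla\tilde H)+L\tilde H+\Pp\big(\mu\,v\otimes v:\nabla\tilde j+\tfrac15\mu|v|^2v\cdot\nabla\tilde\pi\big)=s ,
\end{equation}
where
\[
\|s\|_{T,*}\lesssim\|\nabla^2\tilde\vt\|_T+\|\partial_t\nabla\tilde\vt\|_T+\epsilon_0+\varepsilon\X .
\]
This is controlled by \eqref{c2}.

The coefficient $1/\vt$ in \eqref{E3} cannot be frozen. We keep it, and write
\begin{align}
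\tfrac35\partial_t\tilde\pi+\dv(\tilde j+q[\tilde H])&=-r_2,\label{pi}\\
\partial_t(\tilde j/\vt)+\nabla\tilde\pi+\dv\Pi[\tilde H]&=-\nabla(\partial_t\Phi(\vt))^\sim-\partial_t\big((1/\vt)^\sim\bar j\big).\label{j}
\end{align}
Multiply \eqref{H}, \eqref{pi} and \eqref{j} by $\tilde H/\mu$, $\tilde\pi$ and $\tilde j$, integrate, and add. The last term on the left of \eqref{H} contributes $\int(\nabla\tilde j:\Pi[\tilde H]+\nabla\tilde\pi\cdot q[\tilde H])$, so all flux terms cancel. We obtain
\[
\frac12\frac{\mathrm d}{\mathrm dt}\int\Big(\frac35\tilde\pi^2+\frac{|\tilde j|^2}{\vt}+|\tilde H|_2^2\Big)\rmd x+c\int|\tilde H|_\nu^2\rmd x\le I_1+I_2+I_3,
\]
where
\begin{gather*}
I_1=\int\big(\langle s,\tilde H\rangle-r_2\tilde\pi+(\partial_t\Phi(\vt))^\sim\dv\tilde j\big)\rmd x,\\
I_2=-\frac12\int\partial_t(1/\vt)|\tilde j|^2\rmd x,\qquad I_3=-\int\partial_t\big((1/\vt)^\sim\bar j\big)\cdot\tilde j\rmd x .
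\end{gather*}
By Lemma \ref{freeze} and Proposition \ref{app}(ii),
\[
\int_0^T|I_1|\rmd t\lesssim\big(\|s\|_{T,*}+\delta+\|\partial_t\tilde\vt\|_T+\varepsilon\X\big)\X .
\]
In $I_2$, write $\partial_t(1/\vt)=-\dv\bar m+\partial_t(1/\vt)^\sim$ and integrate the first part by parts. Since $\|\partial_t(1/\vt)^\sim\|_T\lesssim\X$, the bounds \eqref{b1} and \eqref{jm} give
\begin{align*}
\int_0^T|I_2|\rmd t&\lesssim\||\bar m|\tilde j\|_T\|\nabla\tilde j\|_T+\X\||\tilde j|^2\|_T\lesssim\varepsilon\X^2,\\
\int_0^T|I_3|\rmd t&\lesssim\X\||\bar j|\tilde j\|_T+\|\tilde\vt/\tau\|_T\||\tau\partial_t\bar j|\tilde j\|_T\lesssim\varepsilon\X^2 .
\end{align*}
Hence $\sup\|(\tilde j,\tilde\pi,\tilde H)\|+\|\tilde H\|_T$ is controlled.

Next, apply $\Pi$ and $q$ to \eqref{H}. This gives
\[
|\partial_t\Pi[\tilde H]+\St(\tilde j)|+|\partial_tq[\tilde H]+\tfrac25\nabla\tilde\pi|\lesssim|\tilde H|_\nu+|\nabla\tilde H|_\nu+|s|_{1/\nu}.
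\]
Test the two expressions against $\nabla\tilde j$ and $\nabla\tilde\pi$. In the terms with a time derivative, integrate by parts in $t$ and then in $x$. Using $\int\St(\tilde j):\nabla\tilde j\ge\|\nabla\tilde j\|^2$ and \eqref{jm}, we get
\[
\|\nabla(\tilde j,\tilde\pi)\|_T^2\lesssim\big(\sup\|\tilde H\|+\|\tilde H\|_T+\|\nabla\tilde H\|_T+\|s\|_{T,*}\big)\X .
\]
So $\|\nabla(\tilde j,\tilde\pi)\|_T$ is controlled, and by \eqref{jm} so is $\|\nabla\tilde m\|_T$. Equation \eqref{pi} and the identity $\partial_t\tilde m=-\nabla\tilde\pi-\dv\Pi[\tilde H]$ control $\|\partial_t(\tilde m,\tilde\pi)\|_T$. Then \eqref{d2} controls $\|\nabla^2g\|_T$. All time integrals in $\X$ are now controlled.

\emph{Step 4. The remaining suprema.} We have $|\tilde m|\lesssim|\tilde j|+|\nabla\tilde\vt|+|\tilde\vt||\bar\W|$. By \eqref{b1}, $\sup\|\tilde m\|$ is therefore controlled. Write $g=(M_\vt)^\sim+(\tilde S+\tilde H)$. Again by \eqref{b1},
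\[
\|\nabla(M_\vt)^\sim\|+\|\tilde S+\tilde H\|\lesssim\|(\nabla\tilde\vt,\tilde m,\tilde\pi,\tilde H)\|.
\]
This bounds $\nabla g$ at frequencies $|\xi|\le1$, and \eqref{c1} bounds it at the others. Thus $\sup\|\nabla g\|_{H^2}$ is controlled.

Since $\vt=(1+3\pi/5)/\rho$, the chain rule and \eqref{b1} give $\|\nabla\tilde\vt\|_{H^2}\lesssim\|\nabla g\|_{H^2}$. Hence $\sup\|\wt\W\|_{H^2}$ is controlled.

For the last norm we follow \cite{UA} and use that free transport is an isometry of $H^2_x$ for each $v$. By \eqref{mink}, \eqref{b1} and Lemma \ref{bil}, we have $\|\nabla\mathcal N/\nu\|_{\Z^2}\lesssim\varepsilon\X$. Apply Duhamel's formula for $\partial_t+v\cdot\nabla+\nu$ to \eqref{g}. Since $\int_0^t\nu e^{-\nu(t-s)}\rmd s\le1$, Lemma \ref{K} yields
\[
\sup\|\nabla g\|_{\Z^2}\le C(\epsilon_0+\varepsilon\X)+\tfrac12\sup\|\nabla g\|_{\Z^2}+C\sup\|\nabla g\|_{H^2}.
\]
Thus $\X$ is controlled. Taking $\eta=\frac12$ and then $\varepsilon$ small completes the proof.
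\end{proof}

\subsection{Global existence}
The Duhamel estimates of Step 4 also give local existence by contraction. Indeed, on a time interval of length $T_1$ the operator $K_b$ contributes $O(T_1)$, and $\|\mathcal N/\nu\|_{\Z^0}\lesssim(\delta+\|\nabla g\|_{\Z^2})\|g\|_{\Z^0}$. So, whenever $\delta+\|\nabla g\|_{\Z^2}$ is small, the solution extends in $\Z^3$ for a fixed time, during which this quantity grows at most by a fixed factor.

All other terms in $\X$ are continuous in $T$, and they are $O(\epsilon_0)$ at $T=0$. By Proposition \ref{apriori} and a continuity argument, the solution is global and
\begin{equation}\label{glob}
\X\lesssim\epsilon_0\qquad\text{with }T=\infty .
\end{equation}
In particular, $|F-\mu|\lesssim\epsilon_0\mu^{3/4}$.

By the local theory of \cite{DHWY}, nonnegative data with $\langle v\rangle^N(F_0-\mu)/\sqrt\mu\in L^\infty_{x,v}$, $N$ large, generate a unique local mild solution in that class. This solution is nonnegative, and its existence time depends only on that norm. Hence $F$ is unique and nonnegative.

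\section{Large-time behavior}\label{S5}
\subsection{Convergence to the contact wave}
\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{glob}, the function $\int|\nabla^2g|_\nu^2\rmd x$ is integrable in time. It is Lipschitz by \eqref{g} and the bound on $\|\nabla g\|_{\Z^2}$, so it tends to zero. The Gaussian bound in $v$ then gives $\|\nabla^2g\|\to0$. Since $\sup_x|g|_2^2\lesssim\|\nabla g\|\|\nabla^2g\|$ and $\bar F-M_{\bar\vt}=O(\tau^{-1/2})$, we obtain \eqref{unif}.

The physical fields are given by
\[
u=\frac{\vt m}{1+3\pi/5},\qquad \theta=\vt+\frac{2\vt\pi}{5+3\pi}-\frac{|u|^2}3,\qquad \rho\theta-1=\pi-\frac{\rho|u|^2}3 .
\]
The terms $\bar\pi$, $|\bar m|^2$ and $\nabla\bar m$ have order $2$. So \eqref{glob} gives $\|\pi\|_{H^1}+\||u|^2\|_{H^1}\lesssim\epsilon_0$. Moreover,
\[
|u-\bar u|\lesssim|\tilde m|+(|\tilde\vt|+|\pi|)|\bar m| .
\]
The first line of \eqref{main} now follows from \eqref{glob} and \eqref{b1}. The second follows from
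\[
\|(\tilde m,\tilde\pi)\|_{L^\infty}\lesssim\|\nabla(\tilde m,\tilde\pi)\|_{H^1},\qquad
\|\tilde\vt\bar m\|_{L^\infty}^2\lesssim\tau^{-1}\|\nabla\tilde\vt\|\|\nabla^2\tilde\vt\|,\qquad |\bar\pi\bar m|\lesssim\delta\tau^{-3/2}.
\]
Rescaling gives \eqref{rate}.

For fixed $\vt$, the function $M_\vt(1+m\cdot v+\pi|v|^2/(5\vt))$ is the first-order Taylor polynomial of $M_{[\rho,u,\theta]}$ in $(m,\pi)$. Therefore
\[
F-M_{[\rho,u,\theta]}-\B_{\bar\vt}\cdot\nabla\bar\vt-\Lambda=(\B_\vt\cdot\nabla\vt)^\sim+\tilde H+H_2+O(|m|^2+\pi^2).
\]
The right-hand side is $O(\epsilon_0)$ in $L^2$, and $|\Lambda|_2\lesssim\delta\tau^{-3}$. Rescaling gives \eqref{micro}.
\end{proof}

\subsection{Failure of the Navier--Stokes approximation}
We first show that the force due to the thermal stress is not a gradient.

\begin{lemma}\label{curl}
If $\beta(1)\ne0$, $\delta$ is small and $\theta_\infty$ is not constant, then there is a divergence-free field $\phi\in C_c^\infty(\R^3)$ with
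\[
\int\beta(\Theta)\nabla\Theta\otimes\nabla\Theta:\nabla\phi\rmd y\ne0 .
\]
\end{lemma}
\begin{proof}
Suppose that there is no such $\phi$. Then the same is true for $\Theta(r\,\cdot)$, for every $r>0$. By \eqref{T0} and Proposition \ref{profile}, $\Theta(r\,\cdot)\to\theta_\infty$ in $H^1_{\rm loc}(\R^3\setminus\{0\})$ as $r\to\infty$.

The function $\beta$ has one sign on the range of $\theta_\infty$. Setting $f=\int_1^{\theta_\infty}|\beta(s)|^{1/2}\rmd s$, we obtain
\[
0=\operatorname{curl}\dv(\nabla f\otimes\nabla f)=\nabla\Delta f\times\nabla f\qquad\text{in }\R^3\setminus\{0\}.
\]
By homogeneity, $x\cdot\nabla f=0$ and $x\cdot\nabla\Delta f=-2\Delta f$. Hence
\[
0=x\times(\nabla\Delta f\times\nabla f)=2\Delta f\,\nabla f .
\]
Since $\Delta f=0$ almost everywhere on $\{\nabla f=0\}$, it follows that $\Delta f=0$. Thus $f$ is harmonic on $S^2$, and therefore constant. Then $\theta_\infty$ is constant, a contradiction.
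\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Take $\phi$ from Lemma \ref{curl} and $\zeta\in C_c^\infty(1,2)$ with $\int\zeta=1$. Put $w(t,x)=\zeta(t)\phi(x/\sqrt t)$, and choose $R$ so that $w$ is supported in $\Omega=(1,2)\times B_R$. Denote the self-similar solution of Proposition \ref{profile} by $(\vt^g,u^g)$.

Suppose that $\mathcal D_R(T_n)\to0$ for some $T_n\to\infty$. The rescaled fields
\[
(\rho_n,u_n,\theta_n)(t,x)=(\rho^*,\sqrt{T_n}\,u^*,\theta^*)(T_nt,\sqrt{T_n}\,x)
\]
still solve \eqref{NS}. By \eqref{main} and our assumption,
\[
(\rho_n,u_n,\theta_n,\nabla\theta_n)\to(1/\vt^g,u^g,\vt^g,\nabla\vt^g)\qquad\text{in }L^2(\Omega).
\]
Testing \eqref{NS} against $w$ gives
\[
\int_\Omega\Big(\rho_nu_n\cdot\partial_tw+\rho_nu_n\otimes u_n:\nabla w+u_n\cdot\dv(\lambda(\theta_n)\St(w))\Big)=0 .
\]
Since $\rho_n$, $\theta_n$ and $1/\theta_n$ are bounded, every term passes to the limit. Now test the momentum equation of \eqref{ghost} against $w$ and subtract. Only the thermal stress remains:
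\[
0=\int_\Omega\beta(\vt^g)\nabla\vt^g\otimes\nabla\vt^g:\nabla w=\int\beta(\Theta)\nabla\Theta\otimes\nabla\Theta:\nabla\phi\rmd y .
\]
This contradicts the choice of $\phi$.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Theorem \ref{T2}(i)]
\emph{Step 1. Maxwell molecules.} For $\gamma=0$ we use the classical moment identity \cite{IT}
\[
\Pi[Q(G,G)]=-c_b\big(\rho_G\Pi[G]-(m_G\otimes m_G)^\circ\big),\qquad c_b>0,
\]
where $\rho_G$ and $m_G$ are the mass and momentum of $G$. By polarization, $\Pi L_\vt=(c_b/\vt)\Pi$, and hence $\Pi R_\vt=(\vt/c_b)\Pi$. The identity also gives $\Pi[Q(\B_\vt\cdot e,\B_\vt\cdot e)]=0$.

If $G$ is $v\cdot e$ times a radial function, then isotropy gives
\[
\int v_iv_kv_lG\rmd v=q_i\delta_{kl}+q_k\delta_{il}+q_l\delta_{ik},\qquad q=q[G].
\]
Thus $\Pi[(v\cdot e)\B_\vt\cdot e]=-2\kappa(\vt)(e\otimes e)^\circ$. Insert this identity and its $\vt$-derivative into \eqref{coef}. The result is
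\[
\lambda=\frac{\vt}{c_b},\qquad k_1=\frac{2\vt\kappa}{c_b},\qquad k_2=\frac{2\vt\kappa'}{c_b},\qquad \beta=k_2-k_1'=-\frac{2\kappa}{c_b}<0 .
\]

\emph{Step 2. Analyticity.} Let $\gamma$ be complex and close to some $\gamma_0\in(-3,1]$. The first estimate of Lemma \ref{bil}, applied with $\operatorname{Re}\gamma$, shows that the bilinear map $\langle v\rangle^{-\gamma}Q$ is bounded on $X_a$, locally uniformly in $\gamma$. It is holomorphic pointwise in $v$, and hence in operator norm by Cauchy's formula. The same holds for $\langle v\rangle^{-\gamma}\P$.

By Lemma \ref{inv}, the operator $\langle v\rangle^{-\gamma}(L_\vt+\P)$ is invertible on $X_a$ at $(\gamma,\vt)=(\gamma_0,1)$. Its inverse is therefore holomorphic near this point. Taking $a=9/10$, we see that $\B_\vt$ is holomorphic in $(\gamma,\vt)$. The arguments of $R_\vt$ in \eqref{coef}, multiplied by $\langle v\rangle^{-\gamma}$, are then holomorphic with values in $X_{4/5}$. Taking $a=4/5$, we conclude that $k_1$, $k_2$ and $\beta$ are holomorphic. By Step 1, $\beta(1)$ does not vanish identically in $\gamma$.
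\end{proof}

\begin{proof}[Proof of Remark \ref{seven}]
Modulo Hessians and multiples of the identity, the tensor $-\lambda\St(\kappa\nabla\Theta)$ equals $2\lambda'\kappa\nabla\Theta\otimes\nabla\Theta$. The fixed point equation of Proposition \ref{profile} therefore gives
\[
J=-(\kappa^2+2\lambda'\kappa+\beta)(1)\ \mathbb P\dv T_{\lambda(1)}(\nabla\Theta_0\otimes\nabla\Theta_0)+O(\delta^3).
\]
Maxwell molecules have Prandtl number $2/3$ \cite{IT}, which means that $\kappa=\frac32\lambda$. By Step 1, the coefficient equals $(\frac94+3-3)c_b^{-2}=\frac94c_b^{-2}$. Without $\beta$ it equals $\frac{21}4c_b^{-2}$, and the ratio is $7/3$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alazard} T. Alazard, Low Mach number limit of the full Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 180 (2006).
\bibitem{BLUY} C. Bardos, C. D. Levermore, S. Ukai, T. Yang, Kinetic equations: fluid dynamical limits and viscous heating, \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 3 (2008).
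\bibitem{CWW} H.-T. Chang, H. Wang, K.-C. Wu, Time-asymptotic expansion and fluid approximation of the 1D Boltzmann equation with hard potentials, arXiv:2610.34174.
\bibitem{DEL} A. De Masi, R. Esposito, J. L. Lebowitz, Incompressible Navier--Stokes and Euler limits of the Boltzmann equation, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{Duan} R. Duan, On the Cauchy problem for the Boltzmann equation in the whole space: global existence and uniform stability in $L^2_\xi(H^N_x)$, \emph{J. Differential Equations} 244 (2008).
\bibitem{DHWY} R. Duan, F. Huang, Y. Wang, T. Yang, Global well-posedness of the Boltzmann equation with large amplitude initial data, \emph{Arch. Ration. Mech. Anal.} 225 (2017).
\bibitem{EGMW} R. Esposito, Y. Guo, R. Marra, L. Wu, Ghost effect from Boltzmann theory, arXiv:2301.09427; Ghost effect from Boltzmann theory: expansion with remainder, arXiv:2301.09560.
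\bibitem{Guo03} Y. Guo, Classical solutions to the Boltzmann equation for molecules with an angular cutoff, \emph{Arch. Ration. Mech. Anal.} 169 (2003).
\bibitem{Guo04} Y. Guo, The Boltzmann equation in the whole space, \emph{Indiana Univ. Math. J.} 53 (2004).
\bibitem{HLWX} F. Huang, R. Li, X. Wu, L. Xu, Nonlinear stability of planar contact waves for the 3-D compressible Navier--Stokes equations in the whole space, arXiv:2611.09485.
\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang, T. Yang, Justification of diffusion limit for the Boltzmann equation with a non-trivial profile, \emph{Quart. Appl. Math.} 74 (2016).
\bibitem{HXY} F. Huang, Z. Xin, T. Yang, Contact discontinuity with general perturbations for gas motions, \emph{Adv. Math.} 219 (2008).
\bibitem{HY} F. Huang, T. Yang, Stability of contact discontinuity for the Boltzmann equation, \emph{J. Differential Equations} 229 (2006).
\bibitem{IT} E. Ikenberry, C. Truesdell, On the pressures and the flux of energy in a gas according to Maxwell's kinetic theory, I, \emph{J. Rational Mech. Anal.} 5 (1956).
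\bibitem{KP} G. Karch, D. Pilarczyk, Asymptotic stability of Landau solutions to Navier--Stokes system, \emph{Arch. Ration. Mech. Anal.} 202 (2011).
\bibitem{KMN} S. Kawashima, A. Matsumura, T. Nishida, On the fluid-dynamical approximation to the Boltzmann equation at the level of the Navier--Stokes equation, \emph{Comm. Math. Phys.} 70 (1979).
\bibitem{KGF} M. N. Kogan, V. S. Galkin, O. G. Fridlender, Stresses produced in gases by temperature and concentration inhomogeneities. New types of free convection, \emph{Sov. Phys. Usp.} 19 (1976).
\bibitem{LWYZ} Y. Lei, X. Wei, T. Yang, H. Zhao, Optimal time decay of the Boltzmann equation with cutoff soft potentials in the whole space, arXiv preprint, October 2026.
\bibitem{LL} J. Li, Z. Liu, Asymptotic stability of planar viscous contact waves for the three-dimensional full compressible Navier--Stokes equations in the whole space, arXiv:2611.11530.
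\bibitem{LYY} T.-P. Liu, T. Yang, S.-H. Yu, Energy method for Boltzmann equation, \emph{Phys. D} 188 (2004).
\bibitem{Sone} Y. Sone, \emph{Molecular Gas Dynamics: Theory, Techniques, and Applications}, Birkh\"auser, 2007.
\bibitem{Strain} R. M. Strain, Optimal time decay of the non cut-off Boltzmann equation in the whole space, \emph{Kinet. Relat. Models} 5 (2012).
\bibitem{UA} S. Ukai, K. Asano, On the Cauchy problem of the Boltzmann equation with a soft potential, \emph{Publ. Res. Inst. Math. Sci.} 18 (1982).
\bibitem{WY} Y. Wang, Q. Yu, Time-asymptotic stability of generic Riemann solutions for Boltzmann equation, arXiv:2501.04399.
\end{thebibliography}

\end{document}
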